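\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{assumption}{A}
\newtheorem{assumptionC}{C}

\newcommand{\X}{\mathsf X}
\newcommand{\E}{\mathrm E}
\renewcommand{\P}{\mathrm P}
\newcommand{\Q}{\mathrm Q}
\newcommand{\K}{\mathrm K}
\newcommand{\dist}{\mathsf d}
\newcommand{\cost}{\mathsf c}
\newcommand{\eps}{\varepsilon}
\newcommand{\G}{\mathcal G}
\newcommand{\F}{\mathcal F}
\newcommand{\Var}{\operatorname{Var}}

\title{Geometrically ergodic Markov chains are causal functions\\ of independent innovations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a Markov chain satisfying a geometric drift condition, together with either a minorization or a local Wasserstein contraction, is a causal function of an i.i.d.\ sequence with geometric loss of memory. In the Wasserstein case no irreducibility is needed, and the converse holds: the bounded Lipschitz observables of such chains are exactly the bounded Bernoulli shifts with geometric moment contraction. Limit theorems proved under Wu's physical dependence therefore hold for chains that do not regenerate. These facts come from a general criterion. A stationary sequence has an adapted i.i.d.\ representation if and only if two copies with independent pasts can be brought together by a non-anticipating coupling, and the best exponential rates in the two problems agree. When the conditional laws have no atoms, the same condition is necessary and sufficient for the sequence to be generated by its own innovations, which answers Wiener's coding problem. Mixing gives no such rates: we construct a $1$-dependent sequence with no i.i.d.\ representation of accuracy $O(n^{-1-\eta})$.
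\end{abstract}

\noindent\textbf{Keywords:} weak Harris theorem, physical dependence, coupling, Wiener's problem.

\noindent\textbf{MSC:} 60J05, 60G10, 60F17, 37A35.

\section{Introduction}

In this paper we reduce the geometrically ergodic Markov chains studied by Durmus, Moulines, Naumov and Samsonov \cite{DMNS} to independent random variables. For irreducible chains such a reduction is provided by regeneration \cite{Nummelin}. Chains that only contract in a Wasserstein distance, as is common in infinite dimension, need not regenerate. Each inequality for them has required its own argument, based for example on cumulants \cite{DMNS} or on the Poisson equation \cite{DMNSS}. We first recall what a reduction to independent variables provides.

Let $(\eps_t)_{t\in\mathbb Z}$ be i.i.d.\ and uniform on $[0,1]$. A \emph{causal Bernoulli shift} is a sequence
\begin{equation}\label{eq:shift}
Z_t=G(\eps_t,\eps_{t-1},\dots),\qquad t\in\mathbb Z,
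\end{equation}
with $G$ measurable. Let $Z_t^*$ be obtained by replacing $(\eps_s)_{s\le0}$ with an independent copy. The shift has \emph{geometric moment contraction} in $L^p$ \cite{WuShao,Wu} if
\begin{equation}\label{eq:gmc}
\|Z_n-Z_n^*\|_p\le C\rho^n\quad\text{for some }C<\infty,\ \rho<1\text{ and all }n\ge1 .
\end{equation}
Suppose that $Z_0\in L^p$ with $p>2$ and that \eqref{eq:gmc} holds. Put $S_n=\sum_{k<n}(Z_k-\E Z_0)$ and assume that $\sigma^2=\lim\Var(S_n)/n>0$. By Berkes, Liu and Wu \cite{BLW}, the sums can be realized together with a standard Brownian motion $\mathbb B$ so that
\begin{equation}\label{eq:kmt}
S_n-\sigma\mathbb B_n=o(n^{1/p})\quad\text{almost surely}.
\end{equation}
By Jirak \cite{Jirak}, if $p\le3$ and $\Phi$ is the standard normal distribution function, then
\begin{equation}\label{eq:be}
\sup_{t}\bigl|\P\bigl(S_n\le t\sqrt{\Var(S_n)}\bigr)-\Phi(t)\bigr|=O(n^{1-p/2}).
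\end{equation}
Both rates are the optimal ones for independent summands. (These papers replace $\eps_0$ only. Their coefficient is at most $\|Z_n-Z_n^*\|_p+\|Z_{n+1}-Z_{n+1}^*\|_p$.) The same framework gives self-normalized moderate deviations \cite{CSWX}, high-dimensional Gaussian approximation \cite{ZhangWu} and the asymptotics of long-run variance estimators \cite{LiuWu}.

Now let $\Q$ be a Markov kernel with invariant distribution $\pi$, and consider
\begin{equation}\label{eq:Sn}
S_n=\sum_{k=0}^{n-1}\{g(X_k)-\pi(g)\}.
\end{equation}
The chain can always be simulated as $X_{t+1}=F(X_t,\eps_{t+1})$. Properties \eqref{eq:shift} and \eqref{eq:gmc} follow if copies driven by the \emph{same} noise approach each other fast enough \cite{DF,WuShao}. The weak Harris theorem \cite{HMS} gives much less. It couples two copies, and the noise of the second may depend on the positions of both. Couplings chosen pair by pair need not come from a single map $F$. Even without rates, the question of which stationary sequences admit a representation \eqref{eq:shift} goes back to Wiener \cite{Wiener} and Rosenblatt \cite{Rosenblatt}.

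We show that couplings of pairs suffice. At every time we start a new copy of the chain from $\pi$, and we couple the previous copy to it. Each copy is then tied to the next younger one, and the copy of age $a$ depends on only $a+1$ noise variables. As $a\to\infty$, the copies converge to the stationary chain.

Section~\ref{sec:criterion} states the resulting criterion and its consequence for Wiener's problem. Sections~\ref{sec:V} and~\ref{sec:W} apply it to the two sets of conditions in \cite{DMNS}. Section~\ref{sec:mixing} shows that mixing sequences behave differently, and Section~\ref{sec:related} reviews earlier work. Examples are in Section~\ref{sec:applications}, and proofs are in Sections~\ref{sec:proofs} and~\ref{sec:aux}.

\paragraph{Notations}
Throughout, $(\X,\dist)$ is a complete separable metric space, $\Q$ is a Markov kernel on $\X$, and $\pi\Q=\pi$. We set $\G_t=\sigma(\eps_s:s\le t)$, and we split one uniform variable into countably many independent ones whenever convenient. All $\sigma$-fields are compared up to null sets. For a signed measure, $\|\mu\|_V=\int V\,\mathrm d|\mu|$. A \emph{kernel coupling} of $\Q$ is a kernel $\K$ on $\X^2$ such that $\K((x,x'),\cdot)$ has marginals $\Q(x,\cdot)$ and $\Q(x',\cdot)$. We use two standard facts about kernels on Polish spaces \cite{Kallenberg}: they can be disintegrated measurably, and they are images of the uniform law under jointly Borel maps.

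\section{Main results}

\subsection{A coupling criterion}\label{sec:criterion}

A \emph{causal representation} of the chain is a sequence $X_t=G(\eps_t,\eps_{t-1},\dots)$ that has the law of the stationary chain. It is \emph{adapted} if
\[
\P(X_{t+1}\in\cdot\mid\G_t)=\Q(X_t,\cdot),
\]
so that the past noise says no more about the future of the chain than the present state does.

By a \emph{coupling} we mean a Markov chain $(Y_k,Y'_k)_{k\ge0}$ with initial law $\pi\otimes\pi$ whose $k$-th step follows a kernel coupling $\K_k$ of $\Q$. We write
\[
\kappa(k)=\E[1\wedge\dist(Y_k,Y_k')].
\]

\begin{theorem}\label{th:main}
\begin{enumerate}
\item[(a)] Suppose that some coupling satisfies $\sum_k\kappa(k)<\infty$. Then there are an adapted representation $(X_t)$ and sequences $X^{(a)}_t=G_a(\eps_t,\dots,\eps_{t-a})$, $a\ge0$, such that $X_t^{(a)}\to X_t$ almost surely and $(X_t^{(a)},X_t^{(a+1)})$ has the law of $(Y_a,Y'_a)$. For all $n\ge1$, $p\ge1$ and $g\in L^p(\pi)$,
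\begin{equation}\label{eq:transfer}
\begin{gathered}
\E[1\wedge\dist(X_n,X_n^*)]\le2\sum_{k\ge n-1}\kappa(k),\\
\|g(X_n)-g(X_n^*)\|_p\le2\sum_{k\ge n-1}\|g(Y_k)-g(Y_k')\|_p .
\end{gathered}
\end{equation}
\item[(b)] For every adapted representation there is a coupling such that $(Y_k,Y_k')$ has the law of $(X_k,X_k^*)$ for each $k\ge0$.
\end{enumerate}
\end{theorem}
\begin{proof}See Section~\ref{sec:pf-main}.\end{proof}

Thus the best exponential rate of an adapted representation equals the best exponential rate of a coupling. No continuity of $\Q$ is assumed. Without rates we obtain a characterization.

\begin{theorem}\label{th:wiener}
The following are equivalent.
\begin{enumerate}
\item[(i)] Some coupling satisfies $\kappa(k)\to0$.
\item[(ii)] The chain has an adapted representation.
\end{enumerate}
If $\Q(x,\cdot)$ has no atoms for $\pi$-almost every $x$, they are also equivalent to the following.
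\begin{enumerate}
\item[(iii)] There is a Borel function $H$ such that, for the stationary chain, the variables $\xi_t=H(X_t,X_{t-1},\dots)$ are i.i.d.\ uniform and $\sigma(\xi_s:s\le t)=\sigma(X_s:s\le t)$ for all $t$.
\end{enumerate}
\end{theorem}
\begin{proof}See Sections~\ref{sec:pf-qual} and~\ref{sec:pf-wiener}.\end{proof}

\begin{remark}\label{rem:past}
The Markov property is no restriction. For any stationary sequence $(Z_t)$ in $\X$, the pasts $(Z_t,Z_{t-1},\dots)$ form a stationary Markov chain on $\X^{\mathbb N}$, with the metric $\sum_k2^{-k-1}(1\wedge\dist(x_k,x_k'))$. Wiener \cite{Wiener} asked for a causal coding of a sequence with continuous conditional laws into i.i.d.\ variables, together with a causal decoding. This is (iii), and (i) is the exact condition for it. The proof shows that under (i) a generic choice of innovations works.
\end{remark}

\subsection{Geometrically $V$-ergodic Markov chains}\label{sec:V}

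We use the assumptions of \cite{DMNS}.

\begin{assumption}\label{A1}
$\Q V\le\lambda V+b$, where $V:\X\to[\mathrm e,\infty)$ is measurable, $\lambda\in(0,1)$ and $b\ge0$.
\end{assumption}

\begin{assumption}\label{A2}
For some $d$ with $\lambda+2b/(1+d)<1$, some $m\ge1$, some $\eta_0>0$ and some probability measure $\nu$, we have $\Q^m(x,\cdot)\ge\eta_0\nu$ whenever $V(x)\le d$.
\end{assumption}

These imply that $\pi(V)<\infty$ and that, for some $c<\infty$ and $\rho_0<1$ \cite[Theorem 19.4.1]{DMPS},
\begin{equation}\label{eq:Verg}
\|\Q^n(x,\cdot)-\pi\|_V\le c\{V(x)+\pi(V)\}\rho_0^n .
\end{equation}

\begin{theorem}\label{th:V}
Assume A\ref{A1} and A\ref{A2}. Then the chain has a causal representation with $\P(X_n\ne X_n^*)\le C\rho^n$ for some $C<\infty$ and $\rho<1$. Consequently $g(X_t)$ satisfies \eqref{eq:gmc} whenever $p\ge1$ and $g\in L^r(\pi)$ for some $r>p$.
\end{theorem}
\begin{proof}See Section~\ref{sec:pf-V}.\end{proof}

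This is close to what regeneration gives. We include it because it covers every $m$ by the same method as the next result.

\subsection{Geometrically ergodic Markov chains in a Wasserstein semi-metric}\label{sec:W}

We now drop the minorization.

\begin{assumptionC}\label{C1}
The cost $\cost:\X^2\to[0,1]$ is symmetric, lower semicontinuous and zero on the diagonal, and $(1\wedge\dist)^{p_\cost}\le\cost$ for some integer $p_\cost\ge1$.
\end{assumptionC}

\begin{assumption}\label{A3}
For some kernel coupling $\K$, some $m\ge1$, $L\ge1$, $\eta_0>0$, and some $d$ with $\lambda+2b/(1+d)<1$,
\[
\K\cost\le L\cost,\qquad\K^m\cost\le\bigl(1-\eta_0\mathbf 1_{\{V\le d\}^2}\bigr)\cost .
\]
\end{assumption}

Put $\bar V(x,x')=\{V(x)+V(x')\}/2$. Under A\ref{A1}, A\ref{A3} and C\ref{C1}, the invariant distribution is unique, $\pi(V)<\infty$, and
\begin{equation}\label{eq:harris}
\K^n(\cost\bar V)^{1/2}\le C_\K\varrho^n(\cost\bar V)^{1/2},\qquad n\ge0,
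\end{equation}
with explicit $C_\K<\infty$ and $\varrho<1$. This is the weak Harris theorem \cite{HMS}, in the form of \cite[Proposition 1 and Corollary 1]{DMNS}. (For $n<m$, use Cauchy--Schwarz and enlarge $C_\K$.) For $\beta\ge0$, let $[g]_\beta$ be the least constant $M$ with
\[
|g|\le MV^\beta,\qquad|g(x)-g(x')|\le M\cost^{1/2}(x,x')\bar V^\beta(x,x').
\]

\begin{theorem}\label{th:W}
Assume A\ref{A1}, A\ref{A3} and C\ref{C1}. Then the chain has an adapted representation such that, for all $p\ge1$, $0\le\beta<1/p$, $n\ge1$ and $g$ with $[g]_\beta<\infty$,
\begin{equation}\label{eq:W}
\|g(X_n)-g(X_n^*)\|_p\le\frac{2\,[g]_\beta\,C_\K^{\alpha}\,\pi(V)^{\beta+\alpha/2}}{1-\varrho^{\alpha}}\;\varrho^{\alpha(n-1)},\qquad\alpha=\frac1p-\beta .
\end{equation}
\end{theorem}
\begin{proof}See Section~\ref{sec:pf-W}.\end{proof}

One representation serves all observables and all $p$. The next theorem shows that the weak Harris conditions and geometric moment contraction describe the same bounded sequences.

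\begin{theorem}\label{th:converse}
For a bounded stationary real sequence, the following are equivalent.
\begin{enumerate}
\item[(i)] It has the law of $(g(X_t))$, where $(X_t)$ is a stationary chain satisfying A\ref{A1}, A\ref{A3} and C\ref{C1}, and $[g]_0<\infty$.
\item[(ii)] It has the law of a causal Bernoulli shift satisfying \eqref{eq:gmc} with $p=1$.
\end{enumerate}
\end{theorem}
\begin{proof}See Section~\ref{sec:pf-converse}.\end{proof}

By Theorem~\ref{th:W}, any result on the law of a sequence satisfying \eqref{eq:gmc} applies to these chains. We record two.

\begin{corollary}\label{cor}
Assume A\ref{A1}, A\ref{A3} and C\ref{C1}. Let $p>2$, $0\le\beta<1/p$ and $[g]_\beta<\infty$, and suppose that $\sigma^2=\lim\Var_\pi(S_n)/n>0$. Then the sums \eqref{eq:Sn} satisfy \eqref{eq:kmt} for every initial distribution. If $p\le3$, they satisfy \eqref{eq:be} under the initial distribution $\pi$.
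\end{corollary}
\begin{proof}See Section~\ref{sec:pf-W}.\end{proof}

\subsection{Mixing sequences}\label{sec:mixing}

One might expect a similar theorem under fast mixing. It fails even for $1$-dependent sequences, for which $(Z_t)_{t<0}$ and $(Z_t)_{t>0}$ are independent, and even if the representation may use the future of the noise.

\begin{theorem}\label{th:bell}
Let $a_n>0$ tend to $0$. There are a stationary $1$-dependent sequence $(Z_t)$ in $[0,1]$ and infinitely many $n$ with the following property. If $(Z_t)$ is defined on the same space as an i.i.d.\ sequence $(\eps_t)$, and each $\hat Z_t$ is a function of $\eps_{t-n},\dots,\eps_{t+n}$, then
\[
\sup_t\E|Z_t-\hat Z_t|\ge a_n/n .
\]
\end{theorem}
\begin{proof}See Section~\ref{sec:pf-bell}.\end{proof}

\begin{remark}
Take $a_n=1/\log(n+1)$. By Theorems~\ref{th:V} and~\ref{th:converse}, this sequence is not a function of a chain satisfying A\ref{A1} and A\ref{A2}, nor a bounded Lipschitz observable of a chain satisfying A\ref{A1}, A\ref{A3} and C\ref{C1}. Yet the chain of its pasts (Remark~\ref{rem:past}) is within Wasserstein distance $2^{1-n}$ of equilibrium after $n$ steps, from almost every point. So geometric \emph{convergence} cannot replace \emph{contraction} in Theorem~\ref{th:W}.
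\end{remark}

\subsection{Related works}\label{sec:related}

Rosenblatt \cite{Rosenblatt} showed that Wiener's own choice of innovations may fail to generate the sequence. Causal representations were obtained for countable chains by Rosenblatt \cite{Rosenblatt60}, and for a class of chains on general spaces by Hanson \cite{Hanson}. A trivial tail $\sigma$-field does not suffice in general \cite{Ornstein}; see \cite{Laurent} for the history.

If the coding may depend on time, the problem is solved by Vershik's standardness criterion \cite{Vershik}. \'Emery and Schachermayer \cite{ES} express that criterion through non-anticipating couplings. Our condition (i) and the idea of gluing couplings come from this theory, but the theory gives neither a stationary coding nor a rate. For stationary codings, Hoffman and Rudolph \cite{HR} characterized the processes with conditional laws uniform on a fixed finite number of points that are generated by innovations. Part (iii) of Theorem~\ref{th:wiener} is an atomless counterpart of their theorem. Its proof follows the Baire category approach to isomorphism theorems \cite{BKS}, and its last step is akin to the approximation of adapted couplings by maps \cite{BPS}.

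Representations with rates are known for contracting random maps \cite{DF,WuShao}, for countable chains \cite{AS}, and for some hyperbolic dynamical systems \cite{Korepanov}. Korepanov introduced his representation in order to apply \cite{BLW}, as we do in Corollary~\ref{cor}. Couplings of a chain with a lagged copy of itself underlie unbiased simulation \cite{GR,ARV}, and starting copies ever further in the past is the idea of \cite{PW}. We know of no earlier representation theorem under the weak Harris conditions.

For such chains, moment and Bernstein-type inequalities are proved in \cite{DMNS,DMNSS}. Spectral perturbation gives Berry--Esseen bounds under suitable conditions, but the spectral method for strong approximation stops at the error $n^{1/4+\eta}$ \cite{Gouezel}. The rate \eqref{eq:kmt} is classical for Harris chains, where it comes from regeneration; see \cite{MR} and the references there.

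Finitely dependent sequences need not be block factors \cite{BGM}, although they are finitary factors of i.i.d.\ sequences \cite{Spinka}. Restrictions on representing mixing sequences by Harris chains were found in \cite{BB}. Our proof of Theorem~\ref{th:bell} hides the Popescu--Rohrlich correlation \cite{PR} in a long parity constraint and applies the CHSH inequality \cite{CHSH}. Light-cone arguments of this kind are used for shallow circuits in \cite{BGK}.

Our results have three limitations. The generating innovations in Theorem~\ref{th:wiener} come with no rate. The criterion characterizes adapted representations, not all causal ones. The constants in Corollary~\ref{cor}, unlike those in \eqref{eq:W}, are not explicit.

\section{Applications}\label{sec:applications}

In the two examples of \cite{DMNS}, the pCN algorithm and stochastic gradient descent, the coupling is synchronous, so the driving noise already gives a representation. Theorem~\ref{th:main} is needed when the coupling is not of this kind.

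\paragraph{Positively curved chains}
Suppose that the Wasserstein distance between $\Q(x,\cdot)$ and $\Q(x',\cdot)$ is at most $(1-\varkappa)\dist(x,x')$, with $\varkappa\in(0,1)$ \cite{Ollivier}, and that $D=\iint\dist\,\mathrm d\pi\,\mathrm d\pi<\infty$. This covers Glauber dynamics analysed by path coupling. An optimal kernel coupling exists \cite[Chapter 20]{DMPS}, so Theorem~\ref{th:main} gives
\[
\sum_{t=1}^n\E\,\dist(X_t,X_t^{(a)})\le nD(1-\varkappa)^a/\varkappa .
\]
Let $\dist$ be a graph distance and $a\ge\varkappa^{-1}\log\{nD/(\varkappa\eta)\}$. Then, with probability at least $1-\eta$, the whole stationary trajectory $X_1,\dots,X_n$ \emph{equals} the $a$-dependent sequence $X^{(a)}_1,\dots,X_n^{(a)}$. No blocks of observations are discarded, and the state space enters only through $\varkappa$ and $\log D$.

\paragraph{The stochastic Navier--Stokes equation}
Let $(P_t)$ be the semigroup of the vorticity equation on the two-dimensional torus, with the possibly degenerate forcing considered by Hairer and Mattingly \cite{HM}. For small $\eta>0$, let $\dist_\eta$ be the path metric on $L^2$ with weight $\exp(\eta\|w\|^2)$. They prove that $P_t$ multiplies Wasserstein distances for $\dist_\eta$ by at most $C\mathrm e^{-\gamma t}$, with $\gamma>0$, and that $\dist_\eta(0,\cdot)$ and all powers of $\|w\|$ are $\pi$-integrable.

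Fix $T$ with $C\mathrm e^{-\gamma T}<1$. The previous paragraph applies to $\Q=P_T$. A $C^1$ observable with polynomially bounded derivative, such as the energy or the enstrophy, is Lipschitz for $\dist_\eta$ and has all moments. By interpolation, $\|g(Y_k)-g(Y_k')\|_p$ decays geometrically for every $p$. The proof of Corollary~\ref{cor} then applies to the sums of $g(w_{kT})$ whenever $\sigma>0$. It gives \eqref{eq:kmt} for every $p>2$ and every initial vorticity, and \eqref{eq:be} with rate $n^{-1/2}$ in the stationary regime. No synchronization of solutions driven by the same forcing is required.

\section{Proofs}\label{sec:proofs}

Given a coupling, fix Borel maps $F_\pi$, $F_\Q$ and $F_k$ with the following properties. If $U$ is uniform, then $F_\pi(U)\sim\pi$ and $F_\Q(x,U)\sim\Q(x,\cdot)$. If moreover $Y\sim\Q(x,\cdot)$ is independent of $U$, then
\begin{equation}\label{eq:Fk}
\bigl(Y,F_k(x,x',Y,U)\bigr)\sim\K_k((x,x'),\cdot).
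\end{equation}
Split $\eps_t$ into independent uniform variables $U_{t,0},U_{t,1},\dots$

\subsection{Proof of Theorem~\ref{th:main}}\label{sec:pf-main}

(a) Define the copies of age $0,1,2,\dots$ by
\begin{align*}
X_t^{(0)}&=F_\pi(U_{t,0}),\qquad X_t^{(1)}=F_\Q(X_{t-1}^{(0)},U_{t,1}),\\
X_t^{(a+1)}&=F_a\bigl(X_{t-1}^{(a-1)},X_{t-1}^{(a)},X_t^{(a)},U_{t,a+1}\bigr),\qquad a\ge1 .
\end{align*}
By induction, $X_t^{(a)}$ is a fixed function of $\eps_{t-a},\dots,\eps_{t-1}$ and $U_{t,0},\dots,U_{t,a}$. We claim that, for $a\ge1$ and conditionally on $\G_{t-1}$,
\begin{equation}\label{eq:claim}
X_t^{(a)}\sim\Q(X_{t-1}^{(a-1)},\cdot),\qquad(X_t^{(a)},X_t^{(a+1)})\sim\K_a\bigl((X_{t-1}^{(a-1)},X_{t-1}^{(a)}),\cdot\bigr).
\end{equation}
The first statement holds for $a=1$. For any $a$, it implies the second by \eqref{eq:Fk}, because $U_{t,a+1}$ is independent of $\G_{t-1}$ and $X_t^{(a)}$. Taking the second marginal then gives the first statement for $a+1$. This proves \eqref{eq:claim}.

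The pair $(X_t^{(0)},X_t^{(1)})$ has law $\pi\otimes\pi$. By \eqref{eq:claim}, $(X_t^{(a)},X_t^{(a+1)})$ has the law of $(Y_a,Y_a')$ for every $a$. In particular $X_t^{(a)}\sim\pi$, and
\[
\E\sum_a1\wedge\dist(X_t^{(a)},X_t^{(a+1)})=\sum_a\kappa(a)<\infty .
\]
By completeness, $X_t^{(a)}$ converges almost surely to a limit $X_t=G(\eps_t,\eps_{t-1},\dots)$.

For bounded Borel $f$, \eqref{eq:claim} gives $\E[f(X_t^{(a)})\mid\G_{t-1}]=\Q f(X_{t-1}^{(a-1)})$. Lemma~\ref{lem:equal}, applied to $f$ and to $\Q f$, shows that $X_t\sim\pi$ and $\E[f(X_t)\mid\G_{t-1}]=\Q f(X_{t-1})$. So the representation is adapted.

The same lemma gives $g(X_n^{(a)})\to g(X_n)$ in $L^p$. Hence
\[
\|g(X_n)-g(X_n^{(n-1)})\|_p\le\sum_{k\ge n-1}\|g(Y_k)-g(Y_k')\|_p .
\]
The variable $X_n^{(n-1)}$ depends only on $\eps_1,\dots,\eps_n$. The same bound therefore holds with $X_n^*$ in place of $X_n$, and the triangle inequality gives the second line of \eqref{eq:transfer}. The first line follows in the same way.

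\medskip
(b) The variables $X_0$ and $X_0^*$ are independent. For $k\ge1$, condition on the noise up to time $k-1$ and on the independent copy of $(\eps_s)_{s\le0}$. By adaptedness, $X_k$ and $X_k^*$ then have laws $\Q(X_{k-1},\cdot)$ and $\Q(X^*_{k-1},\cdot)$.

Let $\K_k$ be the conditional law of $(X_k,X_k^*)$ given $(X_{k-1},X_{k-1}^*)$. It is a kernel coupling outside a null set, on which we redefine it as the product coupling. By induction on $k$, the resulting chain has the required one-time marginals. \qed

\subsection{Proof of Theorem~\ref{th:wiener}: adapted representations}\label{sec:pf-qual}

Assume (ii). For bounded Borel $g$, the variable $g(X_0)$ is an $L^1$ limit of functions of finitely many $\eps_s$. Hence
\begin{equation}\label{eq:forget}
\E|g(X_k)-g(X_k^*)|\to0 .
\end{equation}
Likewise $X_0$ is a limit in probability of such functions, so $\E[1\wedge\dist(X_k,X_k^*)]\to0$. Theorem~\ref{th:main}(b) gives (i).

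Assume (i). Choose $1>q_1>q_2>\dots$ tending to $0$ with
\[
\sum_{k\ge0}q_j(1-q_j)^k\kappa(k)\le2^{-j}.
\]
Put $W_t=U_{t,0}$. Call $t$ a $j$-reset if $W_t\le q_j$, and let $T_t^j$ be the last $j$-reset not after $t$. Every $(j+1)$-reset is a $j$-reset. Define $X_t^j$ by induction on $j\ge1$, and for fixed $j$ by recursion in time from $T^j_t$:
\[
X_t^j=\begin{cases}
F_\pi(U_{t,j}),&W_t\le q_j,\\
F_\Q(X_{t-1}^j,U_{t,j}),&q_j<W_t\le q_{j-1},\\
F_k(X_{t-1}^{j-1},X_{t-1}^j,X_t^{j-1},U_{t,j}),\quad k=t-T_t^{j-1},&W_t>q_{j-1}.
\end{cases}
\]
Here $q_0=1$, so the third case does not occur for $j=1$. Each $X_t^j$ is a fixed function of $\eps_t,\eps_{t-1},\dots$

Condition on the whole sequence $W$ and on $\G_{t-1}$. The induction used for \eqref{eq:claim} shows that $X_t^j$ has law $\pi$ at a $j$-reset, and law $\Q(X_{t-1}^j,\cdot)$ otherwise. It also shows that, in the third case, the pair $(X^{j-1}_t,X^j_t)$ moves according to $\K_k$. Thus $X_t^j\sim\pi$ given $W$. At a $j$-reset, $X_t^j$ is a fresh draw, independent of $X_t^{j+1}$. Therefore
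\[
\E[1\wedge\dist(X_t^j,X_t^{j+1})]=\E\,\kappa(t-T_t^j)\le2^{-j},
\]
and $X_t^j$ converges almost surely to some $X_t$. For bounded Borel $f$,
\[
\E[f(X_t^j)\mid\G_{t-1}]=q_j\pi(f)+(1-q_j)\Q f(X_{t-1}^j).
\]
Letting $j\to\infty$ and using Lemma~\ref{lem:equal} gives (ii). \qed

\subsection{Proof of Theorem~\ref{th:wiener}: generating innovations}\label{sec:pf-wiener}

Property (iii) implies (ii), with $\eps_t=\xi_t$. For the converse, replace the chain by the chain of its pasts. This preserves the filtration $\F_t=\sigma(X_s:s\le t)$, property (ii) and the absence of atoms. We may thus assume that $\F_t=\sigma(X_t)$.

Call a Borel map $H:\X\to[0,1]$ an \emph{innovation} if $H(X_0)$ is uniform and independent of $\F_{-1}$. The variables $H(X_t)$ are then i.i.d. The set $\mathcal I$ of innovations is closed in $L^1(\pi)$, hence complete. Fix a Borel injection $\phi:\X\to[0,1]$ and put
\[
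e(H)=\inf_{n,\psi}\E\bigl|\phi(X_0)-\psi(H(X_0),\dots,H(X_{-n}))\bigr|,
\]
where $\psi$ ranges over Lipschitz functions. If $e(H)=0$, then $X_0$ is a function of $(H(X_s))_{s\le0}$, and (iii) follows by stationarity. The function $e$ is upper semicontinuous. By Baire's theorem, it suffices to show that $\mathcal I$ is nonempty and that $\{e<\eta\}$ is dense for every $\eta>0$.

\medskip\noindent\textbf{Step 1: invertible innovations.}
Call $H$ \emph{invertible} if $X_0$ is almost surely a function of $X_{-1}$ and $H(X_0)$. The conditional distribution function of $\phi(X_0)$ given $\F_{-1}$ is continuous. Evaluated at $\phi(X_0)$, it gives an invertible innovation, so $\mathcal I\ne\emptyset$.

Given any $H\in\mathcal I$ and an integer $r\ge1$, let $I=\lfloor rH(X_0)\rfloor$. The law of $\phi(X_0)$ given $\F_{-1}$ and $I$ still has no atoms. Let $J$ be its distribution function evaluated at $\phi(X_0)$. Then $(I+J)/r$ is an invertible innovation within $1/r$ of $H$. So invertible innovations are dense. From now on we fix an invertible $H$ and $\eta>0$.

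\medskip\noindent\textbf{Step 2: a randomized innovation.}
Take the coupling of Theorem~\ref{th:main}(b). By \eqref{eq:forget},
\[
\gamma(k)=\E|H(Y_k)-H(Y_k')|+\E|\phi(Y_k)-\phi(Y_k')|\to0 .
\]
Choose $q\in(0,1)$ with $2q+\sum_{k\ge0}q(1-q)^k\gamma(k)<\eta$. Let $(U_t)$ be i.i.d.\ uniform and independent of the chain, and split $U_t$ into $W_t$ and $U_t'$. Call $t$ a reset if $W_t\le q$. Define a second path $R_t$ and variables $\zeta_t$ by
\[
\begin{array}{lll}
R_t=F_\pi(W_t/q),&\zeta_t=W_t,&\text{if $t$ is a reset},\\[2pt]
R_t=F_k(X_{t-1},R_{t-1},X_t,U_t'),&\zeta_t=q+(1-q)H(R_t),&\text{otherwise},
\end{array}
\]
where $k$ is the time since the last reset. Given the reset times, the pair $(X,R)$ runs as the coupling from each reset to the next. This has three consequences.

First, $\zeta_t$ is uniform given $\F_{t-1}$ and $(U_s)_{s<t}$. Indeed, it is uniform on $[0,q]$ at a reset. Otherwise $R_t\sim\Q(R_{t-1},\cdot)$ with $R_{t-1}\sim\pi$, so $H(R_t)$ is uniform.

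Second,
\[
\E|\zeta_0-H(X_0)|+\E|\phi(X_0)-\phi(R_0)|\le2q+\sum_{k\ge0}q(1-q)^k\gamma(k)<\eta .
\]

Third, $R_0$ is a function of $(\zeta_s)_{s\le0}$. The resets are the times with $\zeta_s\le q$. At a reset, $\zeta_s$ determines $R_s$, and invertibility of $H$ determines the following values.

Hence there are $n$ and a Lipschitz $\psi$ such that the function
\[
\Psi(x,z_0,\dots,z_n)=|z_0-H(x)|+|\phi(x)-\psi(z_0,\dots,z_n)|
\]
satisfies
\begin{equation}\label{eq:Psi}
\E\Psi(X_0,\zeta_0,\dots,\zeta_{-n})<\eta .
\end{equation}
It remains to obtain \eqref{eq:Psi} with $H'(X_t)$ in place of $\zeta_t$, for some $H'\in\mathcal I$. This will give $\|H'-H\|_1<\eta$ and $e(H')<\eta$, and since $\eta$ is arbitrary, the required density.

\medskip\noindent\textbf{Step 3: removing the randomization.}
The variable $\zeta_t$ is a fixed function of $X_t,U_t,U_{t-1},\dots$ Let $\delta>0$. Choose $l\ge1$ and $\Xi:\X\times[0,1]^{l+1}\to[0,1]$, Borel in the first variable and continuous in the others, with
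\[
\E|\zeta_0-\Xi(X_0,U_0,\dots,U_{-l})|\le\delta .
\]
For an integer $r$, let $U_t^r$ be the fractional part of $rH(X_t)$, and put $\zeta_t^r=\Xi(X_t,U_t^r,\dots,U_{t-l}^r)$. This variable is $\F_t$-measurable. Let $\Lambda$ be the Lipschitz constant of $\Psi$ in $z$ for the $\ell^1$ norm. Lemma~\ref{lem:fejer}, applied with $A=X_0$ and $h=(H(X_0),\dots,H(X_{-n-l}))$, gives
\begin{equation}\label{eq:Psir}
\limsup_{r\to\infty}\E\Psi(X_0,\zeta^r_0,\dots,\zeta^r_{-n})\le\E\Psi(X_0,\zeta_0,\dots,\zeta_{-n})+\Lambda(n+1)\delta .
\end{equation}

We next show that $\zeta_0^r$ is nearly an innovation. Let $\mathcal W$ be the Wasserstein distance of order one on $[0,1]$, and let $\mathrm{Leb}$ be the uniform law. For $u\in[0,1]^l$, let $\mu(x,u)$ and $\mu_r(x,u)$ be the laws, given $X_{-1}=x$, of $\Xi(X_0,U_0,u)$ and $\Xi(X_0,U_0^r,u)$. Put $w(x,u)=\mathcal W(\mu(x,u),\mathrm{Leb})$, which is continuous in $u$.

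Since $\zeta_0$ is conditionally uniform, $\E w(X_{-1},U_{-1},\dots,U_{-l})\le\delta$. Lemma~\ref{lem:fejer} then gives
\[
\lim_{r\to\infty}\E w(X_{-1},U^r_{-1},\dots,U^r_{-l})\le\delta .
\]
Now apply the same lemma conditionally on $X_{-1}=x$, with $A=X_0$ and $h=H(X_0)$. As parameter take $(u,f)$, where $f$ ranges over the compact set of $1$-Lipschitz functions on $[0,1]$ that vanish at $0$. By Kantorovich duality,
\[
\sup_u\mathcal W(\mu_r(x,u),\mu(x,u))\to0\quad\text{for $\pi$-almost every }x .
\]
The law $\mathcal L_r$ of $\zeta_0^r$ given $\F_{-1}$ is $\mu_r(X_{-1},U^r_{-1},\dots,U^r_{-l})$. By bounded convergence, $\limsup_r\E\,\mathcal W(\mathcal L_r,\mathrm{Leb})\le\delta$.

Order the pairs $(\zeta_0^r,H(X_0))$ lexicographically. Their conditional law given $\F_{-1}$ has no atoms, because $H(X_0)$ is uniform. Let $H^r(X_0)$ be the conditional distribution function for this order, evaluated at the pair. Then $H^r\in\mathcal I$. Given $\F_{-1}$, the variable $\zeta_0^r$ is the quantile of $\mathcal L_r$ at level $H^r(X_0)$. Hence
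\[
\E|H^r(X_0)-\zeta_0^r|=\E\,\mathcal W(\mathcal L_r,\mathrm{Leb}).
\]
Combining this with \eqref{eq:Psir} and stationarity,
\[
\limsup_{r\to\infty}\E\Psi\bigl(X_0,H^r(X_0),\dots,H^r(X_{-n})\bigr)\le\E\Psi(X_0,\zeta_0,\dots,\zeta_{-n})+2\Lambda(n+1)\delta .
\]
By \eqref{eq:Psi}, the right side is less than $\eta$ for small $\delta$. We take $H'=H^r$ with $r$ large. \qed

\subsection{Proof of Theorem~\ref{th:V}}\label{sec:pf-V}

Let $\cost_V(x,x')=\mathbf 1_{\{x\ne x'\}}\{V(x)+V(x')\}$. By \eqref{eq:Verg}, there is $N\ge1$ such that
\[
\|\Q^j(x,\cdot)-\Q^j(x',\cdot)\|_V\le\tfrac12\cost_V(x,x'),\qquad j\in\{N,N+1\}.
\]
Under a maximal coupling of these two laws, the mean of $\cost_V$ equals the left side. Such a coupling can be chosen measurably in $(x,x')$ \cite[Chapter 19]{DMPS}.

Consider the following chain on strings of $1$ to $N+1$ points of $\X$. A string of length at least two loses its first point. A string $(x)$ is replaced by the next $J$ states of the original chain started at $x$, where $J$ is uniform on $\{N,N+1\}$.

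The lengths form a finite, irreducible, aperiodic chain. To get an invariant law, draw the length from its stationary law and then draw a stationary path of that length. Under this law, the first points of the successive strings form a stationary $\Q$-chain, independent of the lengths.

Couple two string chains as follows. They move independently unless both strings have length one. From $(x)$ and $(x')$ they use the same $J$. If $x=x'$, they draw the same string. Otherwise they draw the last points from the maximal coupling, and the intermediate points from the conditional laws given the endpoints.

Start the two chains independently in stationarity, and let $T$ be the first time at which both lengths equal one. This time has a geometric tail and depends only on the lengths. Given $T$, the pair of points at time $T$ has law $\pi\otimes\pi$. Each subsequent block lasts at most $N+1$ steps and at least halves the mean of $\cost_V$. Equal strings remain equal. The probability that the strings differ at time $k$ is therefore at most
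\[
\P(T>k/2)+2\pi(V)\,2^{-\lfloor k/(2N+2)\rfloor},
\]
which decays geometrically.

Apply Theorem~\ref{th:main}(a) to the string chain. The string at time $n$ equals its approximation of age $n-1$ unless two consecutive approximations of ages at least $n-1$ differ. A union bound, followed by taking first points, gives $\P(X_n\ne X_n^*)\le C\rho^n$. Finally, H\"older's inequality gives
\[
\|g(X_n)-g(X_n^*)\|_p\le2\|g\|_r(C\rho^n)^{1/p-1/r}.
\tag*{\qed}
\]

\subsection{Proof of Theorem~\ref{th:W} and Corollary~\ref{cor}}\label{sec:pf-W}

Take $\K_k=\K$ for all $k$, and write $\cost_k=\cost(Y_k,Y_k')$. By \eqref{eq:harris} and Jensen's inequality,
\[
\E\cost_k\le\E\cost_k^{1/2}\le C_\K\pi(V)^{1/2}\varrho^k .
\]
By C\ref{C1}, $\kappa(k)\le(\E\cost_k)^{1/p_\cost}$, so Theorem~\ref{th:main}(a) applies. Since $\alpha+\beta=1/p$, $\alpha\le1$ and $\cost\le1$, H\"older's inequality gives
\[
\|g(Y_k)-g(Y_k')\|_p\le[g]_\beta\,\pi(V)^\beta\bigl(\E\cost_k^{1/(2\alpha)}\bigr)^\alpha\le[g]_\beta\,\pi(V)^\beta\bigl(C_\K\pi(V)^{1/2}\varrho^k\bigr)^\alpha .
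\]
Summing over $k\ge n-1$ in \eqref{eq:transfer} proves \eqref{eq:W}.

In the corollary, $g\in L^p(\pi)$ and $g(X_t)$ satisfies \eqref{eq:gmc}. So \eqref{eq:kmt} and \eqref{eq:be} hold in the stationary case. Now run the $\K$-chain from any pair $(x,x')$. Since $\beta<1/2$, \eqref{eq:harris} shows that $\sum_k|g(X_k)-g(X_k')|$ has finite mean, and hence is almost surely finite.

Draw $x$ from the given initial distribution and $x'$ from $\pi$. The two sequences of partial sums then differ by an almost surely bounded sequence. Gluing this coupling to the coupling of the stationary sums with $\mathbb B$ gives \eqref{eq:kmt}. \qed

\subsection{Proof of Theorem~\ref{th:converse}}\label{sec:pf-converse}

Theorem~\ref{th:W} shows that (i) implies (ii). Assume (ii), with $|G|\le M$, and fix $\theta\in(\rho,1)$. Let $\X$ be the separable Banach space of sequences $x=(x_j)_{j\ge0}$, with $x_j\in L^1([0,1]^j)$ and $x_0\in\mathbb R$, for which
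\[
\|x\|=\sum_{j\ge0}\theta^{-j}\|x_j\|_1<\infty .
\]
Let $\bar G_j(u_1,\dots,u_j)=\E\,G(u_j,\dots,u_1,\eps_0,\eps_{-1},\dots)$. Define $X_t=(X_{t,j})_{j\ge0}$ by
\[
X_{t,j}(u_1,\dots,u_j)=G(u_j,\dots,u_1,\eps_t,\eps_{t-1},\dots)-\bar G_j(u_1,\dots,u_j).
\]
By Jensen's inequality, $\E\|X_{t,j}\|_1\le\|Z_j-Z_j^*\|_1=O(\rho^j)$. So $X_t\in\X$ almost surely. Moreover $Z_t=\bar G_0+X_{t,0}$, and $X_{t+1}=\mathsf T(X_t,\eps_{t+1})$ almost surely, where
\[
\mathsf T(x,u)_j=x_{j+1}(u,\cdot)+\bar G_{j+1}(u,\cdot)-\bar G_j .
\]
By \eqref{eq:gmc}, $\int\|\mathsf T(0,u)\|\,\mathrm du<\infty$. For each $x$, the map $u\mapsto\mathsf T(x,u)$ is Bochner integrable. The limit of its averages over the dyadic intervals containing $u$, set to $0$ where it does not exist, is a jointly Borel version.

Thus $(X_t)$ is a stationary Markov chain. By Fubini's theorem,
\[
\int\|\mathsf T(x,u)-\mathsf T(x',u)\|\,\mathrm du\le\theta\|x-x'\| .
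\]
Hence A\ref{A1} holds with $V(x)=\mathrm e+\|x\|$ and $\lambda=\theta$, and C\ref{C1} holds with $\cost(x,x')=1\wedge\|x-x'\|$.

Let $\K$ use the same $u$ for both copies. By concavity, $\K^m\cost\le1\wedge\theta^m\|x-x'\|\le\cost$ for all $m$. For $d\ge1$, we have $\|x-x'\|\le2d\,\cost$ on $\{V\le d\}^2$. Choosing $d$ large, and then $m$ with $2d\theta^m\le1/2$, gives A\ref{A3}.

Finally, let $g(x)$ be $\bar G_0+x_0$ truncated to $[-M,M]$. Then $[g]_0<\infty$ and $Z_t=g(X_t)$. \qed

\subsection{Proof of Theorem~\ref{th:bell}}\label{sec:pf-bell}

Fix $n\ge1$. Let $(M_t)$ be i.i.d.\ in $\{0,1,*\}$, with $\P(M_t=0)=\P(M_t=1)=1/(64n)$. Call $t$ \emph{marked} if $M_t\ne*$, and call $M_t$ its label. Given $M$, choose bits $B_k$ independently on each interval $(s,t]$ between consecutive marks, uniformly subject to
\begin{equation}\label{eq:parity}
\sum_{s<k\le t}B_k=M_sM_t\pmod2 .
\end{equation}
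The sequence $D_t=(M_t,B_t)$ is stationary and takes six values.

\begin{lemma}\label{lem:bell}
The sequence $(D_t)$ is $1$-dependent. If each $\hat D_t$ is a function of $\eps_{t-n},\dots,\eps_{t+n}$, then $\sup_t\P(\hat D_t\ne D_t)>10^{-6}/n$.
\end{lemma}

\begin{proof}
Let $(s,t]$ be the interval containing $0$. Given $M$, the bits of this interval other than $B_0$ are independent and fair. So $(B_k)_{k<0}$ and $(B_k)_{k>0}$ are conditionally independent. The conditional law of the first family depends only on $(M_k)_{k<0}$, and that of the second only on $(M_k)_{k\ge0}$. This proves $1$-dependence.

Suppose that $\P(\hat D_t\ne D_t)\le10^{-6}/n$ for all $t$, and write $\hat D_t=(\hat M_t,\hat B_t)$. For $a\in\{0,1\}$, let $E_a$ be the event that $\hat M$ has exactly one mark in $[1,n]$ and that its label is $a$. Define $E_{a}'$ in the same way for $[5n+1,6n]$. For the true marks, each of these events has probability
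\[
p_n=\frac1{64}\Bigl(1-\frac1{32n}\Bigr)^{n-1}\in\Bigl[\frac{31}{2048},\frac1{64}\Bigr].
\]
Hence $\P(E_a)$ and $\P(E'_a)$ are at least $p_n-10^{-6}\ge0.015$.

Split the noise into three independent parts: $N=(\eps_t)_{1-n\le t\le2n}$, $N'=(\eps_t)_{4n+1\le t\le7n}$, and the rest $N''$. The event $E_a$ and the position $s$ of its mark depend only on $N$. The event $E'_{a'}$ and the position $t$ of its mark depend only on $N'$. On these events put
\[
\Sigma=\sum_{s<k\le3n}\hat B_k,\qquad\Sigma'=\sum_{3n<k\le t}\hat B_k .
\]
Then $\Sigma$ is a function of $(N,N'')$, and $\Sigma'$ is a function of $(N',N'')$. Let $\mathcal B_{aa'}$ be the event that $E_a\cap E'_{a'}$ occurs and $\Sigma+\Sigma'\ne aa'$ modulo $2$.

Take independent variables $N_0,N_1,N_0',N_1',N''$, where $N_a$ has the law of $N$ given $E_a$, and $N'_{a'}$ has the law of $N'$ given $E'_{a'}$. The four integers
\[
\Sigma(N_a,N'')+\Sigma'(N'_{a'},N'')+aa',\qquad a,a'\in\{0,1\},
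\]
have an odd sum, so at least one of them is odd. Therefore $\sum_{a,a'}\P(\mathcal B_{aa'}\mid E_a\cap E'_{a'})\ge1$, and
\[
\sum_{a,a'}\P(\mathcal B_{aa'})\ge0.015^2=2.25\times10^{-4}.
\]

On the other hand, the four events $\mathcal B_{aa'}$ are disjoint. By \eqref{eq:parity}, each requires one of two things. Either $\hat D\ne D$ somewhere in $[1,6n]$, or $M$ has exactly one mark in each of the two outer blocks and a further mark in $[n+1,5n]$. The middle block contains a mark with probability at most $1/8$, independently of the outer blocks. Hence
\[
\sum_{a,a'}\P(\mathcal B_{aa'})\le6\times10^{-6}+\tfrac18(2p_n)^2<1.3\times10^{-4},
\]
a contradiction.
\end{proof}

Choose $n_1<n_2<\dots$ with $a_{n_j}\le10^{-j-7}$. Take independent sequences $D^j$ as above, with $n=n_j$, and identify their values with the digits $0,\dots,5$. Then $Z_t=\sum_{j\ge1}10^{-j}D_t^j$ is stationary and $1$-dependent.

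Two numbers with digits in $\{0,\dots,5\}$ whose $j$-th digits differ are at least $0.4\times10^{-j}$ apart. Given $\hat Z_t$, let $\hat D_t$ be the $j$-th digit of a nearest such number. If $\hat D_t\ne D_t^j$, then $|Z_t-\hat Z_t|\ge0.2\times10^{-j}$. For $n=n_j$, Lemma~\ref{lem:bell} gives
\[
\sup_t\E|Z_t-\hat Z_t|\ge0.2\times10^{-j}\times10^{-6}/n_j\ge a_{n_j}/n_j .
\tag*{\qed}
\]

\section{Auxiliary proofs}\label{sec:aux}

The first lemma is what allows us to dispense with continuity of $\Q$.

\begin{lemma}\label{lem:equal}
Let $A_j\to A$ in probability in $\X$, with $A_j\sim\pi$ for all $j$. Then $A\sim\pi$, and $g(A_j)\to g(A)$ in $L^p$ for all $p\in[1,\infty)$ and $g\in L^p(\pi)$.
\end{lemma}
\begin{proof}
The first claim follows from convergence in law. For bounded continuous $f$,
\[
\|g(A_j)-g(A)\|_p\le2\|g-f\|_{L^p(\pi)}+\|f(A_j)-f(A)\|_p .
\]
The last term tends to $0$, and such functions $f$ are dense in $L^p(\pi)$.
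\end{proof}

The second is a form of the Riemann--Lebesgue lemma. We write $\{y\}$ for the coordinatewise fractional part.

\begin{lemma}\label{lem:fejer}
Let $A$ be a random element, and let $h$ be uniform on $[0,1]^l$, with arbitrary dependence on $A$. Let $U$ be uniform on $[0,1]^l$ and independent of $A$. Let $\Theta(a,u,\vartheta)$ be bounded, measurable in $a$ and jointly continuous in $(u,\vartheta)$, where $\vartheta$ ranges over a compact metric space. Then, as $r\to\infty$ along the integers,
\[
\sup_\vartheta\bigl|\E\Theta(A,\{rh\},\vartheta)-\E\Theta(A,U,\vartheta)\bigr|\to0 .
\]
\end{lemma}
\begin{proof}
The map $a\mapsto\Theta(a,\cdot,\cdot)$ takes values in a separable Banach space of continuous functions, so it is an $L^1$ limit of simple functions. We may therefore assume that $\Theta=\mathbf 1_S(a)f(u,\vartheta)$. By uniform continuity of $f$, it suffices to treat a single $\vartheta$.

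With $s(y)=\P(A\in S\mid h=y)$, we must show that
\[
\int s(y)f(\{ry\},\vartheta)\,\mathrm dy\to\int s(y)\,\mathrm dy\int f(u,\vartheta)\,\mathrm du .
\]
For continuous $s$, this follows by splitting $[0,1]^l$ into cubes of side $1/r$. The general case follows by approximating $s$ in $L^1$.
\end{proof}

\end{document}
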